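# Cutoff at the Critical Density for the Stochastic Sandpile

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the driven-dissipative stochastic sandpile on finite subsets of $\mathbb Z^d$, $d\ge2$. On the two-dimensional square, and on smooth domains in every dimension, we prove that the chain has cutoff in total variation at time $\rho_cN$. Here $N$ is the number of sites and $\rho_c$ is the critical density of the fixed-energy model. The shape of the domain matters: the statement fails on cubes when $d\ge3$, and for $d\ge4$ the mixing time of the cube is of order $N\log N$.

**Keywords:** stochastic sandpile; Manna model; self-organized criticality; mixing time; cutoff.

## 1 Introduction

The stochastic sandpile, or Abelian Manna model [Man91, Dha99], is a particle system on $\mathbb Z^d$ with one rule. A site holding at least two particles *topples*, sending two of them to independently and uniformly chosen neighbors. In the *fixed-energy* version, the initial numbers of particles are i.i.d. Poisson with mean $\rho$. There is a critical density $\rho_c=\rho_c(d)$ such that every site topples finitely often if $\rho<\rho_c$ and infinitely often if $\rho>\rho_c$. It is known that $0<\rho_c<1$ in all dimensions [RS12, ST17, HHRR22, CFT24].

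Our subject is the *driven-dissipative* version, a Markov chain on $\{0,1\}^V$ for a finite set $V\subseteq\mathbb Z^d$. At each step, a particle is added at a uniform site of $V$ and all possible topplings are performed. Particles that leave $V$ are lost. Since the full configuration can be reached from any other, the chain has a unique stationary distribution $\pi_V$. Writing $T$ for its transition matrix, we ask for the decay of
$$\mathsf d_V(t):=\max_{\sigma\in\{0,1\}^V}\|T^t(\sigma,\cdot)-\pi_V\|_{\rm TV}.$$
Let $\Lambda_L:=\{1,\dots,L\}^d$ and $N:=|V|$.

**Theorem 1.1.** *Let $d\geq 2$ and $V=L\Omega\cap\mathbb Z^d$, where $\Omega\subseteq\mathbb R^d$ is a nonempty bounded open set with $C^2$ boundary, or let $d=2$ and $V=\Lambda_L$. For every $\varepsilon\in(0,\rho_c)$,*
$$\lim_{L\to\infty}\mathsf d_V\big(\lfloor(\rho_c-\varepsilon)N\rfloor\big)=1,\qquad \lim_{L\to\infty}\mathsf d_V\big(\lceil(\rho_c+\varepsilon)N\rceil\big)=0 .$$
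*Moreover, under $\pi_V$ the number of particles divided by $N$ converges to $\rho_c$ in probability.*

So the chain reaches equilibrium as soon as it has received as many particles as the equilibrium state contains. In higher dimensions, corners destroy this property.

**Theorem 1.2.** *Let $V=\Lambda_L$. There are constants $c,C>0$, depending only on $d$, with the following properties.*

*(i) If $d\ge3$ and $L$ is large, then $\mathsf d_V(t)\ge\frac12e^{-Ct/N}$ for all $t$.*

*(ii) If $d\ge4$, then $\mathsf d_V(\lfloor cN\log N\rfloor)\to1$ and $\mathsf d_V(\lceil CN\log N\rceil)\to0$ as $L\to\infty$.*

Levine and Liang [LL24] proposed fast mixing as evidence of universality in a model of self-organized criticality, in contrast with the order $N\log N$ of the deterministic sandpile [HJL19]. For Activated Random Walks (ARW) on a ball, they conjectured cutoff at the stationary density times the volume; see also [LS24]. This was proved on an interval in [HJJM25]. That proof relies on the equality of the stationary and critical densities, known as the density conjecture [DMVZ00], which was established for one-dimensional ARW in [HJJ24, For25].

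For the stochastic sandpile, Campailla and Forien [CF26] found an exact sampling procedure. The work closest to ours is that of Campailla, Kaiser, Sava-Huss and Überbacher [CKSU26], who proved that the mixing time on an interval is of order $N$ and conjectured cutoff there. Theorem 1.1 proves cutoff for $d\ge2$ and identifies its location.

An ARW chain has mixed once every site is likely to have been active [HJJM25]. The stochastic sandpile has a further obstruction, since each site emits an even number of particles. We deal with it in Dhar's algebra of addition operators [Dha99, SD09]. A pair of particles can carry a third one along a path, and this implies that the chain has mixed if, for each site, some order of topplings is likely to build a large pile there. We then show that such piles can be built at every density above $\rho_c$, including at sites next to the boundary.

Several tools come from elsewhere. We estimate odometers by the method of Lawler, Bramson and Griffeath [LBG92]. Comparing a solution with independent problems in small cubes is familiar from stochastic homogenization [CSW05, AS14], and gluing supersolutions by taking their minimum appears in [DDS11, PS13]. Theorem 1.2 applies Wilson's method [Wil04] to the eigenfunctions of [CKSU26]. The role of rarely visited sites was pointed out for ARW in [BS22].

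The paper is laid out as follows. Section 2 fixes the notation. Theorem 1.1 is deduced from three propositions in Section 3, and Theorem 1.2 is proved in Section 4. The three propositions are proved in Sections 5, 6 and 7. The density and odometer estimates that they require are proved in Sections 8 and 9.

## 2 Description of the model

The letters $c,C$ denote positive constants whose values may change. A quantity is *negligible in $R$* if it is $O(R^{-A})$ for every $A$. The implicit constants may depend on fixed parameters such as $d,\rho,\varepsilon$, but not on the sets, sites or configurations involved.

A *cube of side $r$* is a translate $Q$ of $\Lambda_r$, and $3Q$ is the concentric cube of side $3r$. We write $B_R:=[-R,R]^d\cap\mathbb Z^d$, and $\partial V$ for the set of sites outside $V$ with a neighbor in $V$.

### 2.1 Instructions and odometers

Each site $x$ carries a sequence $(\xi^x_k)_{k\ge1}$ of uniformly chosen neighbors, called *instructions*. They are independent of each other and of the initial configuration $\eta$. A toppling at $x$ uses its next two instructions. For $w:\mathbb Z^d\to\mathbb N_0$, let
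$$Dw(x):=-w(x)+\sum_{y\sim x}\#\{k\le w(y):\xi^y_k=x\}.$$
To *stabilize* $\eta$ in a finite set $V$ is to topple sites of $V$ holding at least two particles until there are none. The *odometer* $u_V(x)$ is the number of instructions used at $x$, and $\sigma_V:=(\eta+Du_V)\mathbb 1_V$ is the *stabilization*. We use the following standard properties; see [RS12].

(A1) The odometer does not depend on the order of topplings, and it is nondecreasing in $\eta$ and in $V$.

(A2) If $w:\mathbb Z^d\to2\mathbb N_0$ satisfies $\eta+Dw\le1$ on $V$, then $u_V\le w$.

(A3) After a stabilization, the unused instructions are again i.i.d. and are independent of the past.

The critical density $\rho_c$ is the supremum of those $\rho$ for which $\sup_Vu_V(0)<\infty$ a.s. when $\eta$ is i.i.d. Poisson$(\rho)$ [RS12].

We call a random configuration $\eta$ *scattered* if it consists of finitely many independently placed particles, together with an independent family of independent Poisson numbers of particles at the sites. Deterministic particles are allowed. We write $\bar\eta:=\mathbb E\eta$.

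### 2.2 Random walk estimates

Let $P$ be the transition operator of simple random walk, and let $\Delta:=P-I$. A *lazy step* is a step of $(I+P)/2$. Let $G_V$ be the Green function of the walk killed on leaving $V$. We write $G_V\psi(x):=\sum_{y\in V}G_V(x,y)\psi(y)$ and $\tau_V:=G_V1$. The facts below are classical; see [LaL10].

(W1) $G_V(x,x)\le C\log(2+\tau_V(x))$. Indeed, the killed walk is at $x$ at time $n\geq1$ with probability at most $Cn^{-1}\min\{1,\tau_V(x)/n\}$.

(W2) If $|\Delta f|\le M$ on $x+B_r$, with $r\ge2$, and $x'\sim x$, then
$$|f(x)|\le Cr^{-d}\sum_{x+B_r}|f|+CMr^2,\qquad |f(x')-f(x)|\le Cr^{-1}\max_{x+B_r}|f|+CMr .$$
If $f$ is nonnegative and harmonic there, then $|f(x')-f(x)|\le Cf(x)/r$.

(W3) For a cube $Q$ of side $r$, the function $\tau_Q$ is $Cr$-Lipschitz on $\mathbb Z^d$, is at most $Cr^2$, and has sum at least $cr^{d+2}$. Also $\tau_{B_R}(0)\ge R^2$.

(W4) In continuous time the Green function is the same and the coordinates are independent. A coordinate $Y$ started at $i\ge1$ and stopped at $0$ satisfies $\mathbb EY_t=i$, $\mathbb P(Y_t=j)\le Ci/t$ for $j\ge1$, and $\mathbb P(Y_t>0)\le Ci/\sqrt t$. The last bound has a matching lower bound for $t\ge i^2$. Consequently $\tau_{\Lambda_L}(y)\le Cy_1y_2\log L$ if $d=2$, and $\tau_{\Lambda_L}(y)\le C$ if three coordinates of $y$ equal $1$.

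We measure the density in a cube $Q$ by the weighted average
$$\langle\sigma\rangle_Q:=\frac{\sum_y\tau_Q(y)\sigma(y)}{\sum_y\tau_Q(y)} .$$
Let $Q$ have side $L$, and let $w$ be the probability vector proportional to $\tau_Q$ or to $\mathbb 1_Q$. Translating $w$ by an element of $\Lambda_r$ changes it by at most $Cr/L$ in $\ell^1$. Hence, for $0\le\sigma\le1$,
$$\Big|\sum_zw(z)\langle\sigma\rangle_{z+\Lambda_r}-\sum_zw(z)\sigma(z)\Big|\le Cr/L.\tag{2.1}$$

### 2.3 Addition operators

Fix $V$. For $x\in V$, let $\mathsf a_x$ be the stochastic matrix on $\{0,1\}^V$ that adds a particle at $x$ and stabilizes. Set $\mathsf a_x:=I$ for $x\notin V$. Thus $T=N^{-1}\sum_{x\in V}\mathsf a_x$.

By (A1) and (A3) these matrices commute, and $\mathsf a^\omega:=\prod_x\mathsf a_x^{\omega(x)}$ adds the configuration $\omega$ and stabilizes. For the same reason, $\mathsf a^\omega=\mathbb E[\mathsf a^{\omega'}]$ if $\omega'$ is the configuration reached from $\omega$ by stabilizing a subset of $V$. We call any matrix of the form $\mathbb E[\mathsf a^\omega]$ a *mixture*.

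For $x\in V$, define
$$\mathsf b_x:=\frac1{2d}\sum_{y\sim x}\mathsf a_y,\qquad \mathsf c_x:=\mathsf a_x-\mathsf b_x,\qquad \mathsf m_x:=\frac{\mathsf a_x+\mathsf b_x}2 .$$
The matrix $\mathsf m_x$ adds a particle that has made a lazy step from $x$. The toppling rule says that $\mathsf a_x^2=\mathsf b_x^2$ [Dha99], that is, $\mathsf c_x\mathsf m_x=0$. Since $y\mapsto\mathsf a_y-I$ vanishes outside $V$ and has Laplacian $-\mathsf c_y$ in $V$,
$$\mathsf a_y-I=\sum_{x\in V}G_V(y,x)\,\mathsf c_x.\tag{2.2}$$

Let $\Pi:=\prod_{x\in V}\mathsf m_x$. Then $\mathsf c_x\Pi=0$ for all $x\in V$, so (2.2) gives $A\Pi=\Pi A=\Pi$ for every mixture $A$. Row $\sigma$ of $\Pi$ is the row of $\mathsf a^\sigma\Pi=\Pi$ indexed by the empty configuration. Therefore
$$\text{every row of }\Pi\text{ equals }\pi_V.\tag{2.3}$$
This is a form of the exact sampling theorem of [CF26].

## 3 Cutoff

We now prove Theorem 1.1, assuming three propositions. Given an initial configuration and $x\in V$, let $K_x$ be the number of particles at $x$ after stabilization in $V\setminus\{x\}$. By (A1), it is nondecreasing in the configuration and in $V$.

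**Proposition 3.1.** *Let $V$ be finite, $Z\subseteq V$, and let $A$ be a mixture. For $x\in V$, let $\ell_x$ be the smallest even length of a path in $V$ from $x$ to $Z$, with $\ell_x=\infty$ if there is none. Let $\omega$ be a random configuration, from which the $K_x$ are computed. Then the total variation distance from any row of $A\,\mathbb E[\mathsf a^\omega]\prod_{y\in Z}\mathsf m_y$ to $\pi_V$ is at most*
$$\sum_{x\in V}\tau_V(x)\,\mathbb E\exp\big(-(2d)^{-6\ell_x-12}\lfloor K_x/4\rfloor\big).$$

**Proposition 3.2.** *Let the initial configuration be Poisson$(\rho)$, with $\rho>\rho_c$.*

*(i) If $V=\{y\in\mathbb Z^d:|y-z|<R\}$ with $z\in\mathbb R^d$, and $x\in V$, then $\mathbb P(K_x<\sqrt R)$ is negligible in $R$.*

*(ii) If $d=2$, $V=\Lambda_L$ and $1\le x_1,x_2\le\log L$, then $\mathbb P(K_x<\sqrt{\log L})$ is negligible in $\log L$.*

**Proposition 3.3.** *Let the initial configuration be Poisson$(\rho)$, with $\rho>\rho_c$, and let $\varepsilon>0$. Let $Q$ be a cube of side $s$ such that $3Q\subseteq V$ and $\tau_V\le s^2(\log s)^2$ on $3Q$. Then*
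$$\mathbb P\Big(\Big|s^{-d}\sum_{y\in Q}\sigma_V(y)-\rho_c\Big|>\varepsilon\Big)$$
*is negligible in $s$.*

*Proof of Theorem 1.1.* We start with the upper bound. Let $\rho:=\rho_c+\varepsilon/3$, and write $\lceil(\rho_c+\varepsilon)N\rceil=t_1+t_2$ with $t_2:=\lfloor\varepsilon N/3\rfloor$. We have $T^{t_1}=\mathbb E[\mathsf a^\omega]$, where $\omega$ consists of $t_1$ uniform particles. This configuration can be coupled to dominate a Poisson$(\rho)$ configuration on $V$ with probability at least $1-e^{-cN}$.

Let $V^\circ$ be the set of sites of $V$ whose neighbors all lie in $V$. In $\sum_{y\in V^\circ}\mathsf m_y$, each $\mathsf a_x$ has coefficient at most $1$. Thus
$$T=\frac1N\sum_{y\in V^\circ}\mathsf m_y+\Big(1-\frac{|V^\circ|}N\Big)A_0$$
for a mixture $A_0$. Expanding the power, $T^{t_2}$ is an average of matrices $A\prod_{y\in Z}\mathsf m_y$, where $A$ is a mixture and $Z$ is the random set of those $y$ for which $\mathsf m_y$ was selected at least once. For $W\subseteq V^\circ$,
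$$\mathbb P(Z\cap W=\emptyset)\le e^{-\varepsilon|W|/4}.\tag{3.4}$$
Applying Proposition 3.1 to each term of the average, we get
$$\mathsf d_V(t_1+t_2)\le\sum_{x\in V}\tau_V(x)\,\mathbb E\exp\big(-(2d)^{-6\ell_x-12}\lfloor K_x/4\rfloor\big).\tag{3.5}$$

We assign a scale $R_x$ to each site, according to the type of domain.

- A set $\Omega$ as in the statement is a union of open balls of some radius $r_0>0$. We take $R_x:=r_0L$.
- For the square, by symmetry we may assume $x_1\le x_2\le(L+1)/2$. We take $R_x:=\max\{x_2,\log L\}$. The lattice points of the open disc with center $(x_2,x_2)$ and radius $x_2$ lie in $V$ and include $x$.

In both cases, Proposition 3.2 and monotonicity show that $\mathbb P(K_x<\sqrt{R_x})$ is negligible in $R_x$. We also have $\tau_V(x)\le CR_x^3$, using (W4) for the square.

Put $\ell:=(\log R_x)^{3/4}$. At least $c\ell^d$ sites of $V^\circ$ are joined to $x$ by a path in $V$ of even length at most $\ell$. This is clear for the square. In a ball, one reaches depth $c\ell$ by making $\lfloor\ell/2\rfloor$ steps inward along the coordinate in which $x$ is farthest from the center. Since $3d/4>1$, (3.4) shows that $\mathbb P(\ell_x>\ell)$ is negligible in $R_x$.

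If $\ell_x\le\ell$ and $K_x\ge\sqrt{R_x}$, the exponential in (3.5) is at most $\exp(-R_x^{1/3})$ for large $L$. Hence the term of $x$ in (3.5) is negligible in $R_x$. As $\sum_xR_x^{-d-1}\to0$, we conclude that $\mathsf d_V(t_1+t_2)\to0$.

Next we compute the stationary density. The stabilization of a Poisson$(\rho_c+1)$ configuration has the law of the chain after a Poisson$((\rho_c+1)N)$ number of steps from the empty state. Since $\mathsf d_V$ is nonincreasing, its distance to $\pi_V$ tends to zero. Tile $\mathbb Z^d$ by cubes $Q$ of side $\lfloor\gamma L\rfloor$. Those with $3Q\subseteq V$ cover all but a fraction $C\gamma$ of $V$, and Proposition 3.3 applies to each of them. As $\gamma>0$ is arbitrary, the density under $\pi_V$ converges to $\rho_c$ in probability.

Finally, the chain started from the empty state has at most $t$ particles at time $t$. This gives the lower bound. $\square$

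## 4 Slow mixing on cubes

Here we prove Theorem 1.2, using the eigenfunctions of [CKSU26, Section 3]. For $W\subseteq V$, let $\alpha_W(y)$ be the mean of $(-1)^n$, where $n$ is the number of visits to $W$ made by a walk from $y$ before it leaves $V$. Then $\alpha_W=1$ outside $V$, $\alpha_W=-P\alpha_W$ on $W$, and $\alpha_W=P\alpha_W$ on $V\setminus W$. Hence
$$\Phi_W(\eta):=\prod_y\alpha_W(y)^{\eta(y)}$$
is a bounded martingale during stabilization, and $T\Phi_W=\lambda_W\Phi_W$ with $\lambda_W:=N^{-1}\sum_{y\in V}\alpha_W(y)$.

We have $|\Phi_W|\le1$, and $\Phi_W=1$ at the empty configuration. If $W\ne\emptyset$, then $\alpha_W\not\equiv1$, so $\lambda_W<1$ and $\Phi_W$ has mean zero under $\pi_V$. For $W=\{x\}$,
$$0\le1-\alpha_x(y)\le2G_V(y,x),\qquad 1-\lambda_x\le2\tau_V(x)/N.\tag{4.1}$$

*Proof of Theorem 1.2.* For $x=(1,\dots,1)$, (W4) and (4.1) give $2\mathsf d_V(t)\ge\lambda_x^t\ge e^{-Ct/N}$. This is (i).

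Let $d\ge4$ and $E:=\{(i,1,\dots,1):1\le i\le L\}$, and write $G=G_V$. By (W4), $\tau_V\le C$ on $E$. The strong Markov property then gives $\sum_{x\in E}G(y,x)\le C$ for all $y$. For distinct $x,x'$, the difference $\alpha_{\{x,x'\}}(y)-\alpha_x(y)\alpha_{x'}(y)$ is the covariance of two signs, each equal to $1$ unless the corresponding site is visited. Its absolute value is therefore at most
$$4\big[G(y,x)G(x,x')+G(y,x')G(x',x)+G(y,x)G(y,x')\big].$$
The sum of this expression over $y\in V$ and $x,x'\in E$ is at most $CL$. Using also (4.1), we obtain, with sums over distinct $x,x'\in E$,
$$\sum\|\Phi_{\{x,x'\}}-\Phi_x\Phi_{x'}\|_\infty\le CL,\qquad\sum|\lambda_{\{x,x'\}}-\lambda_x\lambda_{x'}|\le CL/N.\tag{4.2}$$

Consider $\sum_{x\in E}\Phi_x$. By (4.2), under $\pi_V$ it has mean zero and variance at most $CL$. After $t$ steps from the empty state, it has mean at least $Le^{-Ct/N}$ and variance at most $CL(1+t/N)$. For $t=\lfloor cN\log N\rfloor$ with $c$ small, the mean exceeds $L^{3/4}$. Chebyshev's inequality gives $\mathsf d_V(t)\to1$.

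For the upper bound we use (3.5), whose derivation is valid for any $V,t_1,t_2$. Take $t_1=t_2=\lceil C_1N\log N\rceil$ with $C_1$ large. With probability at least $1-N^{-3}$, we have $Z=V^\circ$ and $\omega\ge\frac12C_1\log N$ on $V$. Then $\ell_x\le d+1$ and $K_x\ge\frac12C_1\log N$ for all $x$. Since $\sum_x\tau_V(x)\le CN^2$, the right side of (3.5) tends to zero. $\square$

## 5 From large piles to equilibrium

We turn to Proposition 3.1. Let $\|\cdot\|$ be the largest $\ell^1$ norm of a row of a matrix. It is submultiplicative and equals $1$ on stochastic matrices. The key estimate is the following.

**Lemma 5.1.** *If $x$ and $y$ are joined by a path in $V$ of even length $\ell$, then for every integer $K\ge0$,*
$$\|\mathsf c_x\mathsf m_y\mathsf a_x^K\|\le2\exp\big(-(2d)^{-6\ell-12}\lfloor K/4\rfloor\big).$$

*Proof of Proposition 3.1.* Let $B$ be the matrix in the statement. It is a mixture, so $B\Pi=\Pi$. We telescope the product defining $\Pi$, use that lazy steps are doubly stochastic, and apply (2.2):
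$$\|B-\Pi\|\le\sum_{z\in V}\|B(\mathsf m_z-I)\|\le\sum_{y\in V}\|B(\mathsf a_y-I)\|\le\sum_{x\in V}\tau_V(x)\|B\mathsf c_x\| .$$
If $\ell_x=\infty$, we use $\|B\mathsf c_x\|\le2$. Otherwise, let $y\in Z$ attain $\ell_x$. Stabilizing $\omega$ in $V\setminus\{x\}$ does not change $\mathbb E[\mathsf a^\omega]$ and leaves $K_x$ particles at $x$. Hence $\|B\mathsf c_x\|\le\mathbb E\|\mathsf c_x\mathsf m_y\mathsf a_x^{K_x}\|$. The result follows from Lemma 5.1 and (2.3). $\square$

*Proof of Lemma 5.1.* If $\ell=0$, the left side vanishes, so assume $\ell\ge2$. Consider the stochastic matrix
$$\mathsf s:=\tfrac12(\mathsf a_x\mathsf a_y+\mathsf b_x\mathsf b_y)=\mathsf m_x\mathsf m_y+\tfrac14\mathsf c_x\mathsf c_y .$$
The second expression shows that $\mathsf c_x\mathsf m_y\mathsf s=0$. We will extract a factor $\mathsf s$ from four particles at $x$.

Let $q:=(2d)^{-2}$. For $z\in V$ and neighbors $v,v'$ of $z$, possibly equal, we have the entrywise inequality
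$$\mathsf a_z^2=\mathsf b_z^2\ge q\,\mathsf a_v\mathsf a_{v'}.\tag{5.2}$$
In particular, a pair moves one step at the cost of a factor $q$.

Let $v_0,z_1,v_1,\dots,z_j,v_j$ be a path, not necessarily self-avoiding, that lies in $V$ except possibly for its endpoints. For $1\le i<j$, four applications of (5.2) give
$$\mathsf a_{v_i}\mathsf a_{z_i}^2\ge q^2\,\mathsf a_{v_i}\mathsf a_{z_{i+1}}^2\ge q^3\,\mathsf a_{v_i}^2\mathsf a_{v_{i+1}}\ge q^4\,\mathsf a_{v_{i+1}}\mathsf a_{z_{i+1}}^2 .$$
So a pair can carry a single particle two steps along the path. Starting from two pairs at $z_1$, we split one into particles at $v_0$ and $v_1$. The other carries the particle from $v_1$ to $v_j$ and then returns. This yields
$$\mathsf a_{z_1}^4\ge q^{6j}\,\mathsf a_{v_0}\mathsf a_{v_j}\mathsf a_{z_1}^2.\tag{5.3}$$

We apply (5.3) in two ways. First, extend the given path by arbitrary neighbors $x'$ of $x$ and $y'$ of $y$, so that $z_1=x$ and $j=\ell/2+1$. Averaging over $x'$ and $y'$ gives
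$$\mathsf a_x^4\ge q^{3\ell+6}\,\mathsf b_x\mathsf b_y\mathsf a_x^2 .$$
Second, use the given path itself, so that $v_0=x$ and $j=\ell/2$. Moving two pairs from $x$ to $z_1$ at the start, and one pair back at the end, gives
$$\mathsf a_x^4\ge q^{3\ell+3}\,\mathsf a_x\mathsf a_y\mathsf a_x^2 .$$

With $\delta:=q^{3\ell+6}$, we can thus write $\mathsf a_x^4=\delta\,\mathsf s\,\mathsf a_x^2+(1-\delta)\mathsf r$. The matrix $\mathsf r$ is stochastic and commutes with all the addition operators. Therefore $\mathsf c_x\mathsf m_y\mathsf a_x^{4n}=(1-\delta)^n\mathsf c_x\mathsf m_y\mathsf r^n$, which has norm at most $2e^{-\delta n}$. $\square$

## 6 Collecting particles at a site

In this section we deduce Proposition 3.2 from Proposition 3.3. For $x\in V$, let $U:=V\setminus\{x\}$. Let $h(y):=G_V(y,x)/G_V(x,x)$ be the probability that a walk from $y$ hits $x$ before leaving $V$. Let $\varrho(y)$ be the $\ell^\infty$ distance from $y$ to the complement of $U$.

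We need two lemmas. The first is proved in Section 9, and the second at the end of this section.

**Lemma 6.1.** *Let $\eta$ be scattered, $\Gamma:=\sum_yh(y)\bar\eta(y)$ and $0<\theta<1/3$. Then*
$$\mathbb P\Big(\sum_yh(y)\sigma_U(y)\le(1-3\theta)\Gamma,\ K_x<\theta\Gamma\Big)\le2e^{-\theta^2\Gamma/3}.$$

**Lemma 6.2.** *In case (i) of Proposition 3.2 we have $\tau_V(x)\ge cR$, and in case (ii) we have $\tau_V(x)\ge c\log L$. In both cases, for every $\varepsilon>0$ there is $\delta>0$ such that the following holds when $V$ is large. There is $S\subseteq V$ with $G_V\mathbb 1_S(x)\le\varepsilon\tau_V(x)$ such that every $y\in V\setminus S$ satisfies*
$$\varrho(y)\ge|V|^\delta\qquad\text{and}\qquad\tau_V\le\varrho(y)^2(\log\varrho(y))^{3/2}\ \text{ on }y+B_{\varrho(y)}.$$

*Proof of Proposition 3.2.* Fix a small $\varepsilon>0$ and take $S$ from Lemma 6.2. Consider the dyadic cubes $Q$ that are maximal among those of side at most $\varepsilon\min_Q\varrho$. They are disjoint and cover $V\setminus S$. We keep those that meet $V\setminus S$.

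If such a cube contains $y\notin S$, maximality implies that its side $s$ lies between $\varepsilon\varrho(y)/4$ and $\varepsilon\varrho(y)$. Hence $3Q\subseteq U$ and $\tau_U\le s^2(\log s)^2$ on $3Q$. By Proposition 3.3, outside an event of probability negligible in $|V|$, the density of $\sigma_U$ is at most $\rho_c+\varepsilon$ in all these cubes.

Since $h$ is harmonic in $U$, (W2) gives $\max_Qh\le(1+C\varepsilon)\min_Qh$. Also $\sum_Sh\le\varepsilon\sum_Vh$. Therefore
$$\sum_yh(y)\sigma_U(y)\le(\rho_c+C\varepsilon)\sum_yh(y)$$
outside the same event. As $\rho>\rho_c$, we can fix $\varepsilon$ and $\theta$ so that the right side is at most $(1-3\theta)\Gamma$. Here $\Gamma=\rho\,\tau_V(x)/G_V(x,x)$. By (W1) and Lemma 6.2, $\Gamma$ is at least $cR/\log R$ in case (i) and at least $c\log L/\log\log L$ in case (ii). Lemma 6.1 completes the proof. $\square$

*Proof of Lemma 6.2.* Let $a>0$ be a small constant. In each case we construct $S$ with $G_V\mathbb 1_S(x)\le Ca\,\tau_V(x)$, where $C$ does not depend on $a$.

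**The ball.** The function $F(y):=(R+1)^2-|y-z|^2$ is positive on $V\cup\partial V$ and has $\Delta F=-1$. By optional stopping,
$$R^2-|y-z|^2\le\tau_V(y)\le F(y)\qquad(y\in V).$$
From any site of $V$, a bounded number of steps within $V$ leads to $\{|y-z|\le R-1\}$. It follows that $\tau_V\ge cF\ge cR$ on $V$.

Let $S_a:=\{y\in V:|y-z|>(1-a)R\}$ and $\Psi:=1-\exp(-F/(aR^2))$. By concavity, $\Delta\Psi\le0$ on $V$. At a site of $S_a$ we have $F\le3aR^2$, and some step changes $F$ by at least $cR$. Thus $\Delta\Psi\le-c(aR)^{-2}$ on $S_a$, and
$$G_V\mathbb 1_{S_a}(x)\le C(aR)^2\Psi(x)\le CaF(x)\le Ca\,\tau_V(x).$$

Let $S$ be the union of $S_a$ and $V\cap(x+B_{a^2R})$. If $x\in S_{a/2}$, then $S=S_a$. Otherwise $\tau_V(x)\ge aR^2/2$. In this case, looking at one coordinate shows that the mean time spent in $x+B_{a^2R}$ is at most $Ca^2R^2\le Ca\,\tau_V(x)$. Outside $S$ we have $\varrho\ge a^2R$, and $\tau_V\le(R+1)^2$ everywhere. So $S$ has the required properties.

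**The square.** We use (W4). The $i$-th coordinate reaches $L+1$ before $0$ with probability less than $x_i/L$. So for $(\log L)^2\le t\le L$, the walk is still in $V$ at time $t$ with probability at least $cx_1x_2/t$. This gives $\tau_V(x)\ge cx_1x_2\log L$.

Write $y_-\le y_+$ for the coordinates of $y$ in increasing order, and set
$$S:=\{y\in V:\ y_-\le L^a,\ \text{ or }\ y_-\le ay_+,\ \text{ or }\ y_+\ge L/2\}.$$
Times $t\le L^{2a}$ contribute at most $Cx_1x_2(1+a\log L)$ to $G_V\mathbb 1_S(x)$. Times $t\ge L^2$ contribute at most $Cx_1x_2$, because $\tau_V\le CL^2$. In between, the killed walk is in $S$ with probability at most
$$Cx_1x_2\big(L^at^{-3/2}+at^{-1}+L^{-1}t^{-1/2}\big).$$
Integrating, we find $G_V\mathbb 1_S(x)\le Cx_1x_2(1+a\log L)\le Ca\,\tau_V(x)$.

For $y\in V\setminus S$ we have $y_-/2\le\varrho(y)\le y_-$. Thus $\varrho(y)\ge L^a/2$, and on $y+B_{\varrho(y)}$ we have $\tau_V\le Cy_+^2\log L\le Ca^{-3}\varrho(y)^2\log\varrho(y)$. $\square$

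## 7 The density left by stabilization

This section contains the proof of Proposition 3.3. For a scattered configuration $\eta$, define the *potential*
$$f_V:=G_V(\bar\eta-\sigma_V).$$
We rely on the next three statements, which are proved in Sections 8 and 9.

**Proposition 7.1.** *There is $\rho_*\in[0,1]$ such that, for every $\varepsilon>0$ and all large $L$,*
$$\pi_{\Lambda_L}\big(|\langle\sigma\rangle_{\Lambda_L}-\rho_*|>\varepsilon\big)\le\exp(-L^{1/20}).$$

**Proposition 7.2.** *There is $C_0=C_0(d)$ with the following property. Fix $\rho,\varepsilon>0$. Let $\eta$ be a Poisson$(\rho)$ configuration plus a finite deterministic configuration $\chi$. Let $Q$ be a cube of side $r$ with $3Q\subseteq V$, and suppose that $\chi\le1$ and $G_V(1+\chi)\le r^2(\log r)^3$ on $3Q$. Then*
$$\mathbb P\big(f_V\ge C_0r^2\text{ on }\partial Q,\ |\langle\sigma_V\rangle_Q-\rho_*|>\varepsilon\big)$$
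*is negligible in $r$.*

**Lemma 7.3.** *Let $\eta$ be scattered and $G_V(\bar\eta+1)(x)\le H$. If $H$ exceeds a constant depending only on $d$, then*
$$\mathbb P\big(|u_V(x)-f_V(x)|>H^{3/4}\big)\le\exp(-H^{2/5}).$$

From these we will derive the behavior of the fixed-energy model on both sides of $\rho_*$.

**Proposition 7.4.** *If $\eta$ is Poisson$(\rho)$ with $\rho>\rho_*$, there is $\alpha>0$ such that $\mathbb P(u_{B_R}(0)<\alpha R^2)$ is negligible in $R$.*

**Proposition 7.5.** *If $\eta$ is Poisson$(\rho)$ with $0<\rho<\rho_*$, then $\sup_Vu_V(0)<\infty$ a.s.*

*Proof of Proposition 3.3.* Propositions 7.4 and 7.5 show that $\rho_*=\rho_c$. All assertions below hold outside an event of probability negligible in $s$.

By Proposition 7.4 and (A1), $u_V\ge cs^2$ at all sites within $\ell^\infty$ distance $s/4$ of $Q$. By Lemma 7.3, the same is true for $f_V$, with a smaller $c$. Let $r:=\lfloor\gamma s\rfloor$ with $\gamma$ small. Proposition 7.2 then gives $|\langle\sigma_V\rangle_{z+\Lambda_r}-\rho_c|\le\varepsilon/2$ for all $z\in Q$. We average over $z$ and use (2.1). $\square$

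The proof of Proposition 7.4 rests on the fact that a large active region keeps growing.

**Lemma 7.6.** *Let $\rho>\rho_*$ and $0<\alpha\le(\rho-\rho_*)/3$. Let $\eta$ be Poisson$(\rho)$ plus a finite deterministic configuration $\chi\le1$. Outside an event of probability negligible in $R$, if $u_{B_R}(0)\ge\alpha R^2/4$, then $u_{B_R}(y)\ge\alpha R^2$ for all $|y|\le R/2$.*

*Proof of Proposition 7.4.* Fix $\rho'\in(\rho_*,\rho)$ and $\alpha:=(\rho'-\rho_*)/3$. By monotonicity it suffices to consider powers of two, at the price of reducing $\alpha$ at the end.

First take a Poisson$(\rho')$ configuration plus $\chi=\mathbb 1_{B_{R_0}}$. Then $f_{B_{R_0}}(0)\ge\rho'R_0^2$ by (W3). We apply Lemma 7.3 at scale $R_0$ and Lemma 7.6 at scales $2R_0,4R_0,\dots$. If $R_0$ is a large enough power of two, then with probability at least $1/2$ we have $u_{B_R}(0)\ge\alpha R^2$ at all these scales.

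An independent Poisson$(\rho-\rho')$ configuration dominates $\chi$ with positive probability. So, at density $\rho$, there is $q>0$ such that $\mathbb P(u_{B_R}(0)\ge\alpha R^2)\ge q$ for every power of two $R\ge R_0$.

Now let $R'$ be a power of two of order $\sqrt R$. The cubes $z+B_{R'}$, with $z\in3R'\mathbb Z^d$ and $|z|\le R/2$, are disjoint. With probability at least $1-(1-q)^{c\sqrt R}$, one of them has $u_{z+B_{R'}}(z)\ge\alpha(R')^2$. Apply Lemma 7.6 at density $\rho$, with $\chi=0$, around every such center $z$ and at all scales $2R',4R',\dots,R$. Outside an event of negligible probability, some $z$ satisfies
$$u_{B_{2R}}(0)\ge u_{z+B_R}(0)\ge\alpha R^2.\qquad\square$$

*Proof of Lemma 7.6.* We claim that there is $\delta\in(0,\alpha/20)$ for which the following deterministic statement holds. Let $R\ge\delta^{-2}$ and $r:=\lfloor\delta R\rfloor$. Let $\chi,\sigma\in\{0,1\}^{B_R}$ and $f:=G_{B_R}(\rho+\chi-\sigma)$. Suppose that

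(a) $f\ge-\delta R^2$ and $f(0)\ge\alpha R^2/5$;

(b) $\langle\sigma\rangle_Q\le\rho_*+\delta$ for every cube $Q$ of side $r$ with $3Q\subseteq B_R$ and $f\ge C_0r^2$ on $\partial Q$.

Then $f(y)\ge2\alpha R^2$ for all $|y|\le R/2$.

The claim implies the lemma. Indeed, outside an event of negligible probability, (b) holds by Proposition 7.2, and $|u_{B_R}-f_{B_R}|\le\delta R^2$ by Lemma 7.3.

Suppose that there are counterexamples for a sequence $\delta\to0$. By (W2) and (W3), along a subsequence the functions $R^{-2}f(R\,\cdot)$ converge locally uniformly on $(-1,1)^d$. The limit $w$ is continuous and nonnegative, with $w(0)\ge\alpha/5$. We may also assume that $\chi(R\,\cdot)$ and $\sigma(R\,\cdot)$ converge weakly-$*$ in $L^\infty$ to $\chi_\infty$ and $\sigma_\infty$. Denoting by $\nabla^2$ the continuous Laplacian, we have, in the sense of distributions,
$$-\tfrac1{2d}\nabla^2w=\rho+\chi_\infty-\sigma_\infty .$$

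On compact subsets of $\{w>0\}$, condition (b) eventually applies to every cube of side $r$, since $r/R\to0$. Averaging over translates gives $\sigma_\infty\le\rho_*$ a.e. on $\{w>0\}$. As $\nabla^2w$ is bounded, $w\in W^{2,2}_{\rm loc}$, and its second derivatives vanish a.e. on $\{w=0\}$ [GT01, Theorem 9.9 and Lemma 7.7].

So $w$ is superharmonic, and the strong minimum principle gives $w>0$ everywhere. Then $-\frac1{2d}\nabla^2w\ge\rho-\rho_*\ge3\alpha$ on the whole cube. By comparison, $w(y)\ge3\alpha(1-|y|^2)\ge9\alpha/4$ for $|y|\le1/2$. This contradicts the choice of the sequence. $\square$

*Proof of Proposition 7.5.* Let $\delta:=(\rho_*-\rho)/4$ and let $R$ be large. Put $\varphi_0(y):=\delta(|y|^2+R^2)$, so that $\Delta\varphi_0=\delta$. Let $\varphi$ be $\varphi_0$ rounded up to an even integer. For $x\in\mathbb Z^d$ let
$$U_x:=x+B_s,\qquad s:=\big\lfloor\theta(|x|^2+R^2)^{1/2}\big\rfloor,$$
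where $\theta$ is a small constant.

Add to $\eta$ the particles sent into $U_x$ by the first $\varphi(z)$ instructions of each $z\in\partial U_x$, and stabilize in $U_x$. Let $w_x$ be the resulting odometer on $U_x$, extended by $\varphi$ outside $U_x$. Then $\eta+Dw_x\le1$ on $U_x$. We claim that
$$\mathbb P\big(w_x(x)\ge\varphi(x)\big)\ \text{ is negligible in }s.\tag{7.7}$$

Write $U=U_x$. Let $\chi$ be the deterministic configuration in which each $z\in\partial U$ contributes $\lfloor(\varphi_0(z)+s^{3/2})/(2d)\rfloor$ particles to its neighbor in $U$. By Hoeffding's inequality, $\chi$ dominates the added particles outside an event of negligible probability. So it suffices to bound the odometer $u_U(x)$ of $\eta+\chi$.

The function $G_U\chi$ is the harmonic extension of the boundary values $2d\lfloor(\varphi_0+s^{3/2})/(2d)\rfloor$. It thus equals $\varphi_0+\delta\tau_U+O(s^{3/2})$, and on $U$ we have
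$$f_U=\varphi_0+v+O(s^{3/2}),\qquad v:=G_U(\rho+\delta-\sigma_U).$$
Since $|v|\le\tau_U\le Cs^2$, we can fix $\theta$ so that $f_U\ge s^2$ on $U$.

Let $r:=\lfloor\gamma s\rfloor$ with $\gamma$ small, and let $\bar v(z):=\langle v\rangle_{z+\Lambda_r}$. By Proposition 7.2, outside an event of negligible probability,
$$\Delta\bar v(z)=\langle\sigma_U\rangle_{z+\Lambda_r}-\rho-\delta\ge2\delta\qquad\text{for all }z\in x+B_{s-3r}.$$
On the boundary of this cube, $\bar v\le Crs$ by (W3). Also $|v(x)-\bar v(x)|\le Crs$ by (W2). The maximum principle gives
$$v(x)\le Crs-2\delta(s-3r)^2\le-\delta s^2$$
if $\gamma$ is small enough. Together with Lemma 7.3, this proves (7.7).

Summing (7.7) over $x$, we see that with probability tending to $1$ as $R\to\infty$, $w_x(x)<\varphi(x)$ for every $x\in\mathbb Z^d$. On this event let $w:=\min_xw_x$. Given $y$, choose $x$ with $w(y)=w_x(y)$. Since $w(y)<\varphi(y)$, we must have $y\in U_x$. As $w\le w_x$ with equality at $y$,
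$$\eta(y)+Dw(y)\le\eta(y)+Dw_x(y)\le1.$$
By (A2), $u_V\le w$ for every finite $V$. $\square$

## 8 Density estimates in a cube

We now prove Propositions 7.1 and 7.2. The particles that enter a cube depend on the instructions inside it. We remove this dependence by comparing with a deterministic inflow, and then take a union bound over a small family of inflows.

Let $Q$ be a cube. Each $z\in\partial Q$ has exactly one neighbor in $Q$. Given $g:\partial Q\to\mathbb R$, let $\iota_g$ be the configuration in which each $z\in\partial Q$ contributes $\lfloor g(z)^+/(2d)\rfloor$ particles to that neighbor. Then $G_Q\iota_g$ is the harmonic extension of $2d\lfloor g^+/(2d)\rfloor$. Denote by $\sigma^g_Q$ the stabilization of $\eta+\iota_g$ in $Q$. The next lemma is proved in Section 9.

**Lemma 8.1.** *Let $\eta$ be scattered and let $Q\subseteq V$ be a cube of side $r$. Suppose that $G_V(\bar\eta+1)\le H$ on $Q\cup\partial Q$, with $H$ large. Fix $g:\partial Q\to[-H,H]$ and $p\in[H^{4/5},H]$. Outside an event of probability at most $\exp(-H^{1/3})$, if $|f_V-g|\le p$ on $\partial Q$, then*
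$$\langle\sigma_Q^{g+2p}\rangle_Q-Cp/r^2\le\langle\sigma_V\rangle_Q\le\langle\sigma_Q^{g-2p}\rangle_Q+Cp/r^2,$$
*where $C$ depends only on $d$.*

*Proof of Proposition 7.1.* Let $V=\Lambda_L$ with $L$ large. Place one particle at each site of $V$, let each make a lazy step, and call the result $\eta$. It is scattered and $\bar\eta\le1$. By (2.3), $\sigma_V$ has law $\pi_V$. For the same reason, $\sigma_Q^g$ has law $\pi_Q$ for every cube $Q\subseteq V$ and every deterministic $g$.

Let $\mu_r$ be the mean of $\langle\sigma\rangle_{\Lambda_r}$ under $\pi_{\Lambda_r}$, and set
$$\kappa:=\frac1{10d},\qquad M:=(\log L)^{1/10},\qquad\beta:=M^{-1/d}.$$
Let $\mathcal R_L$ be the set of powers of two in $[L^{1-2\kappa},L^{1-\kappa}]$. For $r\in\mathcal R_L$ write $n:=L/r$, so that $L^{1/10}\le n^d\le L^{1/5}$.

**Counting the potentials.** Use the norm $\|\psi\|^2:=L^{-d}\sum_V\psi^2$. The operator $-\Delta$ with zero boundary values has an orthonormal basis of eigenfunctions indexed by $k\in\Lambda_L$, with eigenvalues $\nu_k$ of order $|k|^2/L^2$.

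Say that $r$ is *quiet* for $\sigma\in\{0,1\}^V$ if the projection of $\bar\eta-\sigma$ on the modes $n/M<|k|\le Mn$ has norm at most $M^{-4}$. We have $\|\bar\eta-\sigma\|\le1$, and each mode lies in at most $C\log M$ of these bands. So at most $CM^8\log M=o(\log L)$ scales fail to be quiet. In particular, nine tenths of $\mathcal R_L$ are quiet for any given $\sigma$.

Suppose that $r$ is quiet for $\sigma$, and let $f:=G_V(\bar\eta-\sigma)$. The modes $|k|>n/M$ of $f$ have total norm at most $Cr^2/M^2$. The remaining part lies in the ellipsoid with semi-axes $1/\nu_k$, $|k|\le n/M$, all of which exceed $r^2/M^2$. By comparing volumes, the logarithm of the size of an $(r^2/M^2)$-separated subset of this ellipsoid is at most
$$\sum_{|k|\le n/M}\log\frac{3M^2}{r^2\nu_k}\le C(n/M)^d\log M\le\beta^3n^d .$$
The last inequality uses $M^{-d}\le\beta^4$. Taking a maximal separated family, we obtain a deterministic set $\mathcal F_r$ of potentials, with $|\mathcal F_r|\le\exp(\beta^3n^d)$, such that
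$$r\text{ is quiet for }\sigma_V\quad\Longrightarrow\quad\|f_V-g\|\le Cr^2/M^2\ \text{ for some }g\in\mathcal F_r.\tag{8.2}$$

Let $Q_z:=z+\Lambda_r$, $J:=\{z:3Q_z\subseteq V\}$ and $p:=\beta r^2$. For $g$ as in (8.2), call $z\in J$ *exceptional* if $|f_V-g|>p$ somewhere on $\partial Q_z$. We have $|\Delta(f_V-g)|\le1$ on $V$. Applying (W2) with radius $c\sqrt\beta\,r$, we find that an exceptional $z$ satisfies
$$\sum_{3Q_z}(f_V-g)^2\ge c\beta^{2+d/2}r^{d+4}.$$
Each site lies in at most $(3r)^d$ of the cubes $3Q_z$. By (8.2), the number of exceptional $z$ is therefore at most $CL^dM^{-4}\beta^{-2-d/2}\le\beta L^d$.

**Averaging over the cubes.** Let $w:=\tau_V/\sum\tau_V$, so that $w\le CL^{-d}$. Fix $r$, $g\in\mathcal F_r$ and a sign, and consider
$$Y:=\sum_{z\in J}w(z)\big(\langle\sigma_{Q_z}^{g\pm2p}\rangle_{Q_z}-\mu_r\big).$$
The terms are centered. The term of $z$ depends only on the instructions in $Q_z$ and on the lazy steps from $Q_z\cup\partial Q_z$. So the terms with $z$ in one residue class modulo $r+2$ are independent.

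Thus $Y$ is an average, over the classes, of sums of at most $Cn^d$ independent centered variables bounded by $Cn^{-d}$. Hoeffding's lemma and convexity give $\mathbb Ee^{\theta Y}\le\exp(C\theta^2n^{-d})$ for all $\theta\in\mathbb R$. Hence
$$\mathbb P(|Y|>\beta)\le2\exp(-c\beta^2n^d).$$

Let $\mathcal G$ be the event that $|Y|\le\beta$ for all $r$, all $g\in\mathcal F_r$ and both signs, and that the implication of Lemma 8.1 holds for all $r$, $g\in\mathcal F_r$ and $z\in J$, with $H=CL^2$. The lemma applies because $p\ge\beta L^{9/5}$. The bound on $|\mathcal F_r|$ gives $\mathbb P(\mathcal G)\ge1-\exp(-L^{1/20})$.

On $\mathcal G$, take a quiet $r$ and $g$ as in (8.2). Sum the inequalities of Lemma 8.1 over the non-exceptional $z\in J$ with weights $w(z)$. The other sites $z$ have total weight at most $C\beta$. By (2.1),
$$|\langle\sigma_V\rangle_V-\mu_r|\le C\beta\qquad\text{on }\mathcal G,\text{ for every quiet }r.\tag{8.3}$$

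**Identifying the limit.** Let $\rho_L$ be the value of $\langle\sigma_V\rangle_V$ at some outcome in $\mathcal G$. By (8.3), $|\rho_L-\mu_r|\le C\beta$ for nine tenths of $\mathcal R_L$. Any two outcomes share a quiet scale, so $|\langle\sigma_V\rangle_V-\rho_L|\le C\beta$ throughout $\mathcal G$.

If $L\le L'\le L^{1+\kappa/4}$, the sets $\mathcal R_L$ and $\mathcal R_{L'}$ overlap in more than half of each. Hence some $\mu_r$ is close to both $\rho_L$ and $\rho_{L'}$, and
$$|\rho_L-\rho_{L'}|\le C(\log L)^{-1/(10d)}.$$
These bounds decay geometrically along a sequence $L_{j+1}=\lfloor L_j^{1+\kappa/4}\rfloor$. Therefore $\rho_L$ converges, and its limit $\rho_*$ has the stated property. $\square$

*Proof of Proposition 7.2.* Put $H:=(\rho+1)r^2(\log r)^3$ and $p:=\varepsilon'r^2$. We choose $\varepsilon'\in(0,1)$ so that the error $Cp/r^2$ in Lemma 8.1 is at most $\varepsilon/2$.

On $3Q$ we have $|f_V|\le H$ and $|\Delta f_V|\le\rho+1$. By (W2), $f_V$ is $Cr(\log r)^3$-Lipschitz on $Q\cup\partial Q$. Consider the possible restrictions of $f_V$ to $\partial Q$ that are at least $C_0r^2$. We can select at most $\exp((\log r)^C)$ of them so that every other one is within uniform distance $p$ of a selected one. By Lemma 8.1 and a union bound, it suffices to show that, outside an event of negligible probability,
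$$|\langle\sigma_Q^{g\pm2p}\rangle_Q-\rho_*|\le\varepsilon/2\qquad\text{for all selected }g.\tag{8.4}$$

Generate the Poisson part of $\eta$ by letting every particle of a Poisson$(\rho)$ configuration $\zeta$ make a lazy step. Let $Z:=\{y\in Q:\zeta(y)\ge1\}$, and define $\ell_x$ as in Proposition 3.1 for the domain $Q$. The event that $\ell_x>(\log r)^{3/4}$ for some $x\in Q$ has probability at most $r^d\exp(-c(\log r)^{3d/4})$, which is negligible. This event does not depend on $g$. We condition on a value of $\zeta$ outside it.

Fix $g$ and a sign, and let $\omega:=\iota_{g\pm2p}$. The conditional law of $\sigma_Q^{g\pm2p}$ is a row of $A\,\mathsf a^\omega\prod_{y\in Z}\mathsf m_y$, where $A$ is a mixture and the operators are those of $Q$. If $C_0$ is large, then on $Q$
$$G_Q\omega\ge(C_0-2)r^2-2d\ge4\tau_Q+r^2 .$$

Apply Lemma 6.1 to $\omega$ in the domain $Q$, with $\theta=1/4$. Since stable configurations are bounded by $1$, the first condition in that lemma always holds. Moreover $\Gamma\ge cr^2/\log r$ by (W1). Thus, for each $x\in Q$, we have $K_x\ge r^{3/2}$ with probability at least $1-e^{-r}$.

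By Proposition 3.1, the conditional law of $\sigma_Q^{g\pm2p}$ is within $e^{-\sqrt r}$ of $\pi_Q$. By Proposition 7.1, each inequality in (8.4) fails with conditional probability at most $2\exp(-r^{1/20})$. A union bound over $g$ proves (8.4). $\square$

## 9 Estimating the odometer

It remains to prove Lemmas 8.1, 7.3 and 6.1.

*Proof of Lemma 8.1.* Let $u^\pm$ and $\sigma^\pm$ be the odometer and the stabilization of $\eta+\iota_{g\pm2p}$ in $Q$, and let $t:=(4H)^{3/4}$. We have $G_Q(\bar\eta+\iota_{g\pm2p}+1)\le4H$ and $r^2\le CH$. By Lemma 7.3 and Hoeffding's inequality, the following hold outside an event of probability at most $\exp(-H^{1/3})$.

(a) $|u_V-f_V|\le t$ on $Q\cup\partial Q$.

(b) $|u^\pm-G_Q(\bar\eta+\iota_{g\pm2p}-\sigma^\pm)|\le t$ on $Q$.

(c) For all $z\in\partial Q$ and $k\le3H$, the number of the first $k$ instructions at $z$ that point into $Q$ is within $t$ of $k/(2d)$.

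Suppose also that $|f_V-g|\le p$ on $\partial Q$. Note that $t/p\to0$ as $H\to\infty$. By (a) and (c), the configuration of particles sent into $Q$ during the stabilization in $V$ lies between $\iota_{g-2p}$ and $\iota_{g+2p}$. On $Q$, the function $u_V$ is the odometer obtained by adding these particles to $\eta$ and stabilizing in $Q$. By (A1),
$$u^-\le u_V\le u^+\qquad\text{on }Q.\tag{9.1}$$

On $Q$, the potential $f_V$ is the sum of $G_Q(\bar\eta-\sigma_V)$ and the harmonic extension of its values on $\partial Q$. Since $f_V\ge-t$ there, these values are within $4p$ of $2d\lfloor(g\pm2p)^+/(2d)\rfloor$. By (a), (b) and the maximum principle,
$$|u^\pm-u_V-G_Q(\sigma_V-\sigma^\pm)|\le5p\qquad\text{on }Q.$$
Now sum over $Q$, using $\sum_QG_Q\sigma=\sum_Q\tau_Q\sigma$. The lemma follows from (9.1) and (W3). $\square$

For the last two proofs we follow [LBG92]. Suppose that we empty a finite set by moving single particles according to the instructions. The number of instructions used at each site does not depend on the order of the moves [DF91]. If the particles are moved out one at a time, they perform independent random walks. Alternatively, we may stabilize first and then move out the remaining particles. By (A3), given the stabilization, these also perform independent random walks.

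*Proof of Lemma 7.3.* Assume $x\in V$. Emptying $V$ in these two ways gives $W=u_V(x)+W'$. Here $W$ and $W'$ count the visits to $x$ of independent killed walks started from $\eta$ and from $\sigma_V$, respectively.

Let $G_*:=G_V(x,x)$, which is at most $C\log H$ by (W1). The number $n$ of visits by a walk from $y$, conditioned to be positive, is geometric with mean $G_*$. So $\mathbb En^k\le k!\,G_V(y,x)G_*^{k-1}$. For $|\theta|\le1/(2G_*)$, this gives
$$\mathbb E[e^{\theta n}-1-\theta n]\le2\theta^2G_*G_V(y,x).$$
We use $\log a\le a-1$ for the independently placed particles, and the exponential formula for the Poisson ones, to get
$$\mathbb E\exp\big(\theta(W-G_V\bar\eta(x))\big)\le\exp(2\theta^2G_*H).$$
Taking $\theta=\pm H^{-1/4}/(8G_*)$, we obtain
$$\mathbb P\big(|W-G_V\bar\eta(x)|>H^{3/4}/2\big)\le2\exp\big(-H^{1/2}/(32G_*)\big).$$
Conditionally on $\sigma_V$, the same bound holds for $W'-G_V\sigma_V(x)$, because $G_V\sigma_V(x)\le H$. Subtracting the two estimates proves the lemma. $\square$

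*Proof of Lemma 6.1.* Emptying $U=V\setminus\{x\}$ in the two ways gives $W=K_x+W'$. Now $W$ is the total number of particles that end at $x$, and $W'$ is the number that arrive there after the stabilization.

The variable $W$ is a sum of independent Bernoulli and Poisson variables with total mean $\Gamma$. Thus $\mathbb P(W<(1-\theta)\Gamma)\le e^{-\theta^2\Gamma/2}$. Given $\sigma_U$, the variable $W'$ is a sum of independent Bernoulli variables with total mean $\sum_yh(y)\sigma_U(y)$. If this mean is at most $(1-3\theta)\Gamma$, Bernstein's inequality bounds the conditional probability of $W'>(1-2\theta)\Gamma$ by $e^{-\theta^2\Gamma/3}$. Outside these two events, $K_x\ge\theta\Gamma$. $\square$
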